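\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\odd}{odd}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The length of the longest path in a random hypergraph}
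\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic length of the longest $j$-tight path in the binomial random $k$-uniform hypergraph on both sides of its phase transition. For $j\ge2$ we locate this length up to an additive error of optimal order, from the subcritical range through the critical window to any constant factor below the Hamiltonicity threshold. For $j=1$ we do the same in the subcritical range, and we find the leading constant in the barely supercritical range.

The last result is new even for graphs: if $\eps\to0$ and $\eps^3n\to\infty$, then with high probability the longest path and the longest cycle in $G(n,(1+\eps)/n)$ have length $\big(\frac34+\frac{\pi}{2\sqrt3}+o(1)\big)\eps^2n$.
\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s and R\'enyi~\cite{ER} discovered that a giant component appears in the random graph $G(n,p)$ as $p$ passes $1/n$. Its order has long been known with great precision. Much less is known about the longest path that it contains.

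\subsection{Paths in random graphs}
Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that for constant $c>1$, whp\footnote{With high probability, that is, with probability tending to $1$ as $n\to\infty$.} $G(n,c/n)$ has a path of linear length. For $p=(1+\eps)/n$ with $\eps\to0$ and $\eps^3n\to\infty$, {\L}uczak~\cite{L91} showed that the longest cycle has length between $(\frac43+o(1))\eps^2n$ and $(2+o(1))\eps^2n$. Kemkes and Wormald~\cite{KW} lowered the upper constant to $1.7395$, and Anastos~\cite{A22} raised the lower one to $1.581$. Finding the true constant is Open Question~5.1.3 in Krivelevich's notes~\cite{Kri}. We show that it is
\[
\gamma:=\frac34+\frac{\pi}{2\sqrt3}=1.6568\ldots,
\]
as a special case of a theorem about hypergraphs.

\subsection{Main result: paths in hypergraphs}
Fix integers $1\le j<k$ and put $m:=k-j$. Let $H=H^k(n,p)$ be the hypergraph on $[n]$ that contains each $k$-set independently with probability $p$.

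\begin{definition}
The \emph{$j$-tight path} $P_\ell$ of length $\ell$ has vertices $v_1,\dots,v_{m\ell+j}$ and edges $e_i=\{v_{m(i-1)+1},\dots,v_{m(i-1)+k}\}$ for $i\in[\ell]$. If $j=1$ the path is called \emph{loose}, and identifying its first and last vertex gives a \emph{loose cycle}.
\end{definition}

Let $L$ be the length of the longest $j$-tight path in $H$. Let $a\in[m]$ satisfy $a\equiv k\pmod m$, and put
\[
b:=m-a,\qquad \lambda:=a!\,b!,\qquad p_0:=\frac1{\binom ma\binom{n-j}{m}}=\frac{\lambda}{(n-j)_m},
\]
where $(x)_i$ is the falling factorial. We always write $p=(1+\eps)p_0$, and we allow $\eps=\eps(n)$ to be negative.

Cooley, Garbe, Hng, Kang, Sanhueza-Matamala and Zalla~\cite{CGHKSZ} proved that $L$ has a phase transition at $p_0$. For small $|\eps|$ with $|\eps|^3n\to\infty$, their bounds are as follows, up to lower order terms. If $\eps<0$, then $-L\ln(1+\eps)$ lies between $j\ln n+3\ln|\eps|$ and $j\ln n$. If $\eps>0$ and $j\ge2$, then $L$ lies between $\eps n/m^2$ and $2\eps n/m^2$. If $\eps>0$ and $j=1$, then $L$ lies between $\eps^2n/(4m^2)$ and $2\eps n/m^2$.

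We close all three gaps. Define
\[
\mu_t:=(n)_{mt+j}\,(p/\lambda)^t,\qquad
\theta:=|\eps|+\sqrt{\frac{\ln n}{n}},\qquad
\ell^*:=\max\{t:\mu_t\ge\theta^{-3}\}.
\]
Up to a constant factor, $\mu_t$ is the expected number of copies of $P_t$ in $H$.

\begin{theorem}\label{thm:main}
Let $p=(1+\eps)p_0$, where $1+\eps$ stays in a fixed compact subset of $(0,e^m)$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item\label{it:one} Suppose that $j\ge2$, or that $j=1$, $\eps<0$ and $|\eps|^3n\to\infty$. Then for every $\omega=\omega(n)\to\infty$, whp
\[
|L-\ell^*|\le\omega/\theta .
\]
\item\label{it:two} Suppose that $j=1$, $\eps\to0$ and $\eps^3n\to+\infty$. Then whp
\[
L=(\gamma+o(1))\frac{\eps^2n}{(k-1)^2},
\]
and the same holds for the length of the longest loose cycle.
\end{enumerate}
\end{theorem}

In~\ref{it:one}, $\omega$ cannot be replaced by a constant (Remark~\ref{rem:sharp}). Evaluating $\ell^*$ gives the following.

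\begin{corollary}\label{cor:main}
Under the hypotheses of Theorem~\ref{thm:main}\ref{it:one}, the following hold whp.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $\eps<0$ and $|\eps|^3n\to\infty$, then
\[
\frac{j\ln n+3\ln|\eps|-\omega}{-\ln(1+\eps)}\le L\le\frac{j\ln n+3\ln|\eps|+\omega}{-\ln(1+\eps)}.
\]
\item If $j\ge2$ and $\eps\to0$, then
\[
L=(1+o(1))\,\frac{\eps n+\sqrt{\eps^2n^2+2m^2n(j\ln n+3\ln\theta)}}{m^2}.
\]
In particular, $L=(2+o(1))\eps n/m^2$ if $\eps\sqrt{n/\ln n}\to+\infty$, and $L=(1+o(1))\sqrt{(2j-3)n\ln n}/m$ if $p=p_0$.
\item If $j\ge2$ and $p=cp_0$ for a constant $1<c<e^m$, then $L=(x+o(1))n/m$, where $x\in(0,1)$ is the unique solution of
\[
1+\frac{(1-x)\ln(1-x)}{x}=\frac{\ln c}{m}.
\]
\end{enumerate}
\end{corollary}

By monotonicity, (c) gives $L=(1-o(1))n/m$ whp when $p\ge e^mp_0$. So for $j\ge2$ the asymptotic value of $L$ is now known for all $p=\Omega(p_0)$.

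\subsection{Related work}
Cooley~\cite{Coo} extended the lower bound of~\cite{CGHKSZ} for $j\ge2$ to $p=cp_0$ and to cycles. For $j=1$ and small constant $\eps>0$, Cooley, Kang and Zalla~\cite{CKZ} lowered the upper bound to $(2\eps^2/m^2+O(\eps^3))n$, which left a factor of $8$. For graphs, the term $3\ln|\eps|$ in Corollary~\ref{cor:main}(a) appears in {\L}uczak's work on the subcritical diameter~\cite{L98}.

For $j\ge2$, the second moment method was used to find $j$-tight Hamilton cycles by Dudek and Frieze~\cite{DF}, Narayanan and Schacht~\cite{NS} and Chin~\cite{Chin}. Our lower bound in~\ref{it:one} follows the latter two papers in sorting overlaps by their components. When $j=2$ we use Chin's idea of applying small subgraph conditioning~\cite{RW} to short paths. The work specific to our setting is to obtain estimates that are uniform through the critical window, and an upper bound that gains the factor $\theta^3$ over the first moment.

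The view of the young giant as a cubic kernel with exponential edge lengths goes back to~\cite{L91}; see also~\cite{DKLP}. Anastos~\cite{A22} builds heavy paths in this kernel greedily and joins them using edges set aside in advance. We keep that two-stage plan, but solve the first stage optimally. For this we follow the scheme of Aldous's solution of the random assignment problem~\cite{Ald}, which passes to an infinite tree and solves a distributional equation there. We return to the finite graph using a polyhedral theorem of Edmonds and Johnson~\cite{EJ}. Marinari and Semerjian~\cite{MS} studied long cycles by the related, non-rigorous cavity method.

\subsection{Paper overview}
Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:second} and~\ref{sec:first} prove the two bounds in Theorem~\ref{thm:main}\ref{it:one}. For part~\ref{it:two}, we describe the core of $H$ in Section~\ref{sec:core}, find an optimal system of paths in its kernel in Section~\ref{sec:kernel}, and join these paths in Section~\ref{sec:join}. Section~\ref{sec:proof} assembles the proofs, and Section~\ref{sec:concl} lists what remains open.

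\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants that may change from line to line. We omit floors and ceilings where they do not matter. For a hypergraph $F$ without isolated vertices, $|F|$ and $v(F)$ are its numbers of edges and vertices.

We use two correlation inequalities. Harris's inequality says that decreasing events are positively correlated. The BK inequality~\cite{BK} says that increasing events occur on pairwise disjoint sets of edges with probability at most the product of their probabilities.

\subsection{Structure of $j$-tight paths}
Cut the vertex sequence of $P_\ell$ into consecutive \emph{parts} of sizes $a,b,a,b,\dots,a$. Every edge is a union of parts. A \emph{segmented path} is such a sequence of parts, with no order inside the parts. There are $\Theta((n)_{m\ell+j}\lambda^{-\ell})$ segmented paths of length $\ell$ on $[n]$, so $H$ contains $\Theta(\mu_\ell)$ of them in expectation. Away from the two ends, distinct non-empty parts lie in distinct sets of edges. Hence $P_\ell$ has $O(\lambda^\ell)$ automorphisms (see also~\cite[Section~2.1]{CGHKSZ}).

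Let $F\subseteq P_\ell$ be connected, in the sense of edges sharing vertices, with first edge $e_i$ and last edge $e_{i+t-1}$. We call $\{i,\dots,i+t-1\}$ its \emph{interval} and $t$ its \emph{span}. Then $v(F)=mt+j$.

\begin{lemma}\label{lem:emb}
Let $F\subseteq P_\ell$ be connected, with span $t$ and $t-g$ edges. The image of any embedding of $F$ in $P_\ell$ has span $t$, and at most $C^{g+1}\lambda^{t-g}$ embeddings have an image with a given interval.
\end{lemma}

\begin{proof}
We have $|e_i\cap e_{i'}|=\max\{0,k-m|i-i'|\}$. So an embedding preserves the distance between the indices of successive edges of $F$. It cannot change direction at one of these edges, since that would enlarge the intersection of the preceding and the following edge. Thus it acts on indices as a translation or a reflection, and the interval leaves at most two choices for this action. Finally, $F$ is a union of at most $g+1$ runs of consecutive edges, and the vertices of a run of $q$ edges can be mapped in $O(\lambda^q)$ ways.
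\end{proof}

\subsection{The expected number of paths}
Here and in Sections~\ref{sec:second} and~\ref{sec:first} we assume the hypotheses of Theorem~\ref{thm:main}\ref{it:one}. Put
\[
f(t):=\ln\mu_t,\qquad d_t:=f(t+1)-f(t)=\ln\frac{(n-j-mt)_m\,p}{\lambda},\qquad \Lambda:=\ln(\mu_0\theta^3).
\]
If $j\ge2$, then $\Lambda=\Theta(\ln n)$. If $j=1$, then $\theta\sim|\eps|$ and $\Lambda=\ln(|\eps|^3n)+o(1)$. In both cases $\Lambda\to\infty$, and we may assume that $\omega\le\sqrt\Lambda$. From the formula for $d_t$,
\begin{equation}\label{eq:concave}
d_0=\ln(1+\eps),\qquad d_{t-1}-d_t\ge m^2/n,
\end{equation}
and $d_{t-1}-d_t=O(1/n)$ as long as $n-mt=\Omega(n)$. Stirling's formula gives
\begin{equation}\label{eq:stirling}
\frac{f(t)}{n}=\frac xm\ln(1+\eps)-x-(1-x)\ln(1-x)+o(1),\qquad\text{where }x=\frac{mt}n.
\end{equation}

\begin{lemma}\label{lem:profile}
Let $\ell=\ell^*+y/\theta$, where $|y|\le\omega$. Then $n-m\ell=\Omega(n)$, and:
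\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $\ell=\Theta(\Lambda/\theta)$ if $\eps\le0$, and $\ell=\Theta(\theta n)$ if $\eps>0$;
\item $\Lambda/\ell+\ell/n=\Theta(\theta)$ and $-d_\ell=\Theta(\theta)$;
\item $\ln(\mu_\ell\theta^3)=-\Theta(1)\,y+O(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of~\eqref{eq:stirling} is negative and bounded away from $0$ for $x$ near $1$. Hence $n-m\ell^*=\Omega(n)$, and so $f(0)-f(\ell^*)=\Lambda+O(1)$. By~\eqref{eq:concave} and the upper bound following it, this reads
\[
-\ell^*\ln(1+\eps)+\Theta\big(\ell^*(\ell^*-1)/n\big)=\Lambda+O(1).
\]
So $\ell^*$ has order $\Lambda/(|\eps|+\sqrt{\Lambda/n})$ if $\eps\le0$, and order $\eps n+\sqrt{\Lambda n}$ if $\eps>0$. This proves (a) for $\ell^*$. The first part of (b) follows, as $\Lambda=O(\ln n)=O(\theta^2n)$. The second follows from
\[
-d_{\ell^*}=\frac{f(0)-f(\ell^*)}{\ell^*}+\Theta(\ell^*/n).
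\]
Moving from $\ell^*$ to $\ell$ changes the length by $o(\ell^*)$ and the slope $d_t$ by $O(\omega/(\theta n))=o(\theta)$. This gives all the claims for $\ell$.
\end{proof}

\subsection{Extending a path}
Consider a rooted tree of \emph{states}. Each state has at most $N_0$ \emph{candidates}, which are $k$-sets, and each candidate leads to at most $M$ new states. Assume that a candidate never appears again below itself.

\begin{lemma}\label{lem:tree}
The probability that some branch of $h$ steps from the root uses only edges of $H$ is at most $\pi_h$, where $\pi_0=1$ and
\[
\pi_{h+1}=1-\big(1-p+p(1-\pi_h)^M\big)^{N_0}.
\]
\end{lemma}

\begin{proof}
We use induction on $h$. For a candidate at the root, consider the event that it is not in $H$ or that none of its states starts such a branch of $h$ steps. The presence of the candidate is independent of everything below it. So by Harris's inequality this event has probability at least $1-p+p(1-\pi_h)^M$. These events are decreasing, and we apply Harris's inequality again.
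\end{proof}

\section{Second moment method: lower bound}\label{sec:second}

\begin{proposition}\label{prop:lower}
Whp $H$ contains a copy of $P_\ell$, where $\ell=\ell^*-\omega/\theta$.
\end{proposition}

Let $Z$ be the number of copies of $P_\ell$ in $H$ divided by its expectation. Let $A$ be a fixed copy of $P_\ell$ on $[n]$ and let $B$ be a uniformly random one. Put $\alpha_F:=p^{-|F|}\,\PP(F\subseteq B)$. Then
\begin{equation}\label{eq:Z2}
\EE Z^2=\EE\, p^{-|A\cap B|}=\sum_{F\subseteq A}(1/p-1)^{|F|}\,\PP(F\subseteq B)\le1+\sum_{t=1}^{\ell}R_t,
\end{equation}
where $R_t$ is the sum of $\alpha_F$ over those $F\subseteq A$ whose components have spans adding up to $t$. Note that $\PP(F\subseteq B)$ is the number of embeddings of $F$ in $P_\ell$ divided by $(n)_{v(F)}$.

\subsection{Counting overlaps}

\begin{lemma}\label{lem:overlap}
If $j\ne2$ or $\theta\to0$, then $\sum_tR_t=o(1)$. If $j=2$ and $\theta=\Omega(1)$, then $\sum_{t>K}R_t\le Ce^{-cK}+o(1)$ for every $K\ge0$, where $c$ and $C$ do not depend on $K$.
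\end{lemma}

\begin{proof}
Put $u:=\ell-t+1$, and suppose that $F$ has $r$ components, so that $v(F)=mt+jr$. Their spans, from left to right, can be chosen in $\binom{t-1}{r-1}$ ways. Their intervals are disjoint and non-adjacent, so they can be placed in at most $\binom ur$ ways. The intervals of their images in $P_\ell$ can be placed in at most $r!\binom ur\le u^r$ ways. Given all these intervals, Lemma~\ref{lem:emb} shows that a component of span $s$ contributes at most
\[
\sum_g\binom sg C^{g+1}(\lambda/p)^{s-g}\le C(\lambda/p)^s(1+Cp)^s
\]
to the number of embeddings weighted by $p^{-|F|}$. We have $(1+Cp)^t=O(1)$. Also $(n)_{mt+jr}\ge(n)_{mt+j}(cn)^{j(r-1)}$, because $n-m\ell=\Omega(n)$. Therefore
\[
R_t\le\frac{Cu^2}{\mu_t}\sum_{r\ge1}\frac{(Ctu^2/n^j)^{r-1}}{((r-1)!)^2}\le\frac{Cu^2}{\mu_t}\exp\Big(Cu\sqrt{t/n^j}\Big).
\]

The last exponent is at most $t(\ell-t)/(4n)+O(1)$. For $j\ge2$ this follows from $C\sqrt t\le t/4+C^2$. For $j=1$ the exponent is $O(\sqrt{\ell^3/n})=O(\Lambda^{3/2}e^{-\Lambda/2})=o(1)$.

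Let $D:=f(0)-f(\ell)$. By Lemma~\ref{lem:profile}, $D=(1+o(1))\Lambda$ and $D\le\Lambda+O(1)$. By~\eqref{eq:concave},
\[
f(t)\ge f(0)-\frac{tD}{\ell}+\frac{t(\ell-t)}{2n}.
\]
Hence
\begin{equation}\label{eq:Rt}
R_t\le Cu^2\exp\Big(-f(0)+\frac{tD}\ell-\frac{t(\ell-t)}{4n}\Big).
\end{equation}

For $t\ge\ell/2$, the exponent in~\eqref{eq:Rt} is at most
\[
-f(\ell)-(\ell-t)\Big(\frac D\ell+\frac\ell{8n}\Big)\le-f(\ell)-c\theta(\ell-t).
\]
So these terms sum to $O(\theta^{-3}/\mu_\ell)$, which is $o(1)$ by Lemma~\ref{lem:profile}(c).

Now consider $t<\ell/2$. If $\theta\ell\le\Lambda^2$, these terms sum to
\[
O(\ell^3\mu_0^{-1}e^{\Lambda/2})=O\big((\theta\ell)^3e^{-\Lambda/2}\big)=o(1).
\]
Otherwise Lemma~\ref{lem:profile}(a) shows that $\eps>0$, so $j\ge2$ and $\ell=\Theta(\theta n)$. Also $D/\ell=o(\theta)$. Then~\eqref{eq:Rt} gives $R_t\le C\theta^2n^{2-j}e^{-c\theta t}$. The sum over $t$ is $O(\theta n^{2-j})$, and both claims follow.
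\end{proof}

In the first case of Lemma~\ref{lem:overlap}, Proposition~\ref{prop:lower} follows from Chebyshev's inequality. By passing to subsequences, it remains to treat the second case.

\subsection{Small subgraph conditioning for $j=2$}
Let $j=2$ and $\theta=\Omega(1)$, and fix $K$. Let $\cF$ be the family of all copies on $[n]$ of non-empty connected subhypergraphs of $P_K$. Define
\[
\chi_F:=\prod_{e\in F}(\one_{e\in H}-p),\qquad Y:=\sum_{F\in\cF}\alpha_F\chi_F,\qquad \sigma^2:=\sum_{F\in\cF,\,F\subseteq A}\alpha_F.
\]
By Lemma~\ref{lem:overlap}, $\sigma$ is bounded by a constant independent of $K$, and we pass to a subsequence on which it converges. Averaging over $A$ shows that $\sigma^2=\sum_{F\in\cF}\alpha_F^2p^{|F|}$.

If $F$ has bounded size and components $F_i$, then $\alpha_F\le(1+o(1))\prod_i\alpha_{F_i}$. So~\eqref{eq:Z2} and Lemma~\ref{lem:overlap} give
\begin{equation}\label{eq:Z2b}
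\EE Z^2\le e^{\sigma^2}+Ce^{-cK}+o(1).
\end{equation}

\begin{lemma}\label{lem:clt}
The variable $Y$ converges in distribution to $\mathcal N(0,\sigma^2)$. Conditioned on $A\subseteq H$, it converges to $\mathcal N(\sigma^2,\sigma^2)$.
\end{lemma}

\begin{proof}
Without conditioning, the $\chi_F$ are orthogonal, so $Y$ has mean $0$ and variance $\sigma^2+o(1)$. With conditioning, its mean is $\sum_{F\in\cF,F\subseteq A}\alpha_F(1-p)^{|F|}=\sigma^2+o(1)$.

In either model, expand the $r$-th cumulant of $Y$, for $r\ge2$, over tuples $F_1,\dots,F_r\in\cF$. The joint cumulant of the $\chi_{F_i}$ is $O(p^{|\bigcup_iF_i\setminus A|})$. It vanishes unless the tuple can be ordered, starting from any chosen member, so that each later member shares an edge with an earlier one.

Put $\exc(F):=v(F)-m|F|$. Then $\alpha_F=O(n^{1-\exc(F)})$ for $F\in\cF$. A subhypergraph of a $2$-tight path with $q$ components has $\exc\ge2q$. We sum over $F_1,\dots,F_r$ in turn. Suppose that $F':=F_i\cap(A\cup F_1\cup\dots\cup F_{i-1})$ has $q$ components. There are $O(n^q)$ choices for $F'$. If $i\ge2$, then $q\ge1$ and there are only $O(n^{q-1})$ choices. Given $F'$, the sum of $\alpha_{F_i}p^{|F_i\setminus F'|}$ over $F_i$ is $O(n^{1-\exc(F')})=O(n^{1-2q})$.

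So $F_1$ contributes a factor $O(n)$, or $O(1)$ if it shares an edge with $A$, and each later $F_i$ contributes $O(1/n)$. Thus the $r$-th cumulant is $O(n^{2-r})$, which tends to $0$ for $r\ge3$. Moreover, the two variances differ only in pairs containing an edge of $A$, and so by $O(1/n)$. The method of moments completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower} in the remaining case]
Let $\Gamma\sim\mathcal N(0,\sigma^2)$, let $g(y):=e^{y-\sigma^2/2}$, and let $g_T:=\min\{g,T\}$. By symmetry and Lemma~\ref{lem:clt},
\[
\EE[Zg_T(Y)]=\EE[g_T(Y)\mid A\subseteq H]\to\EE g_T(\Gamma+\sigma^2)=\EE[g(\Gamma)g_T(\Gamma)].
\]
Also $\EE g_T(Y)^2\to\EE g_T(\Gamma)^2$. Both limits tend to $e^{\sigma^2}$ as $T\to\infty$. So for large fixed $T$, \eqref{eq:Z2b} gives $\EE(Z-g_T(Y))^2\le2Ce^{-cK}+o(1)$. For $0<\zeta<1$ it follows that
\[
\PP(Z=0)\le\PP(g(\Gamma)\le\zeta)+2C\zeta^{-2}e^{-cK}+o(1).
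\]
Since $\sigma$ is bounded independently of $K$, we make the right side arbitrarily small by choosing first $\zeta$ and then $K$.
\end{proof}

\begin{remark}\label{rem:sharp}
For fixed $y$ and $\ell=\ell^*+\lceil y/\theta\rceil$ we have $\theta^{-3}/\mu_\ell=O(1)$, and the proof of Lemma~\ref{lem:overlap} gives $\EE Z^2=O(1)$. Hence $\PP(L\ge\ell)\ge1/\EE Z^2$ is bounded away from $0$.
\end{remark}

\section{First moment method: upper bound}\label{sec:first}

To gain the factor $\theta^3$, we count paths that can be extended by $1/\theta$ edges at both ends. Each end saves a factor $\theta$, and a slightly longer path contains $1/\theta$ such paths.

\begin{proposition}\label{prop:upper}
Let $\ell=\ell^*+\omega/\theta$ and $h=\lceil1/\theta\rceil$. Then whp $L<\ell+3h$.
\end{proposition}

\begin{proof}
Fix a segmented path $Q$ of length $\ell$. We apply Lemma~\ref{lem:tree} with the forward extensions of $Q$ as states. A candidate consists of the last $j$ vertices and $m$ unused vertices, so we may take $N_0=\binom{n-j-m\ell}{m}$. The new vertices can be split into two parts in $M=\binom ma$ ways. By Lemma~\ref{lem:profile}(b), $N_0Mp=e^{d_\ell}\le1$. Therefore
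\[
\pi_{i+1}\le1-(1-\pi_i/N_0)^{N_0}\le\pi_i-\pi_i^2/6,
\]
which gives $\pi_h\le6/h$. The same bound holds for backward extensions.

By the BK inequality, the expected number of segmented paths of length $\ell$ in $H$ that extend to a path with $h$ more edges at each end is $O(\mu_\ell/h^2)$. If $L\ge\ell+3h$, there are at least $h$ of them. So $\PP(L\ge\ell+3h)=O(\mu_\ell\theta^3)=o(1)$, by Lemma~\ref{lem:profile}(c).
\end{proof}

\section{The loose case: the core}\label{sec:core}

In Sections~\ref{sec:core}--\ref{sec:join} we assume the hypotheses of Theorem~\ref{thm:main}\ref{it:two}, so $m=k-1$. Let $I$ be the bipartite incidence graph of $H$. Its \emph{nodes} are the vertices and the hyperedges of $H$. The \emph{core} $\cC$ is the largest subgraph of $I$ with minimum degree at least $2$. A \emph{branch node} is a node of degree at least $3$ in $\cC$.

We use one fact about the giant component: whp $H$ has a component with $(2+o(1))\eps n/m$ vertices~\cite{BR,CKK}.

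\begin{definition}
Consider bipartite degree sequences, indexed by $n$, with all degrees at least $2$, total degree $S$ on each side, and $N$ nodes of degree $3$. They are \emph{admissible} if $N\to\infty$, $N=o(S)$, and the nodes of degree at least $4$ have total degree $o(N)$.
\end{definition}

\begin{lemma}\label{lem:core}
Whp $\cC$ has admissible degrees and $S=(4+o(1))\eps^2n/m^2$ edges, and every loose path in $H$ has only $o(S)$ hyperedges outside $\cC$.
\end{lemma}

\begin{proof}
Put $M_0:=2\eps^2n/m^2$.

\emph{Upper bounds.} Fix $K\ge1$ and let $h=\lceil K/\eps\rceil$. By Lemma~\ref{lem:tree} with $N_0=\binom{n-1}m$ and $M=m$, a given vertex starts a path of length $2h$ in $I$ with probability at most $\pi_h$. Expanding the recursion gives
\[
\frac1{\pi_{i+1}}=\frac1{(1+\eps)\pi_i}+\frac m2+O(\eps+\pi_i).
\]
As $\eps\to0$, the recursion tends to a critical one. So for each $\eta>0$ there is a constant $i_0$ such that $\pi_i\le\eta$ for all $i\ge i_0$ and large $n$. Iterating from $i_0$ and letting $\eta\to0$, we obtain
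\[
\pi_h\le(1+o(1))\frac{2\eps}{m(1-e^{-K})}.
\]

An \emph{arm} at a node $z$ is a path of length $2h+2$ in $I$ that starts at $z$. Arms are \emph{disjoint} if they share only $z$. By the BK inequality, a given vertex or hyperedge has $d$ disjoint arms with probability at most $(C\eps)^d/d!$. The same bound holds if we condition on the presence of some hyperedges that the arms must avoid, except at $z$. More precisely, for $d=2$, the expected number of hyperedges with two disjoint arms is at most
\begin{equation}\label{eq:twoarms}
\binom nkp\binom k2\pi_h^2\le(1+o(1))\frac{M_0}{(1-e^{-K})^2}.
\end{equation}

We next compare arms with degrees in $\cC$. The expected number of hyperedges containing $d$ given vertices is $O(n^{1-d})$, and it is $(1+\eps)/(n-1)$ for $d=2$. Let $J$ be a graph with $O(h)$ edges, bounded degrees and $O(1)$ nodes of degree other than $2$. It follows that $I$ contains $O(n^{v(J)-e(J)})$ labelled copies of $J$ in expectation. There are $O(h^3)$ minimal connected graphs with two cycles and $O(h)$ edges, and $h^3/n\to0$. So whp every ball of radius $2h+2$ in $I$ contains at most one cycle. The expectations below are restricted to this event.

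Let $z$ have degree $d\ge2$ in $\cC$, and follow a non-backtracking walk in $\cC$ from each of its $d$ edges. One of the following holds:
\begin{itemize}
\item $z$ has $d$ disjoint arms;
\item $z$ lies on a cycle of length $O(h)$ and has $d-2$ disjoint arms avoiding it;
\item $z$ is joined to such a cycle by a path of length $O(h)$, and has $d-1$ disjoint arms avoiding both.
\end{itemize}
The expected number of nodes of the last two kinds is
\[
O(h)\frac{(C\eps)^{d-2}}{(d-2)!}+O(h^2)\frac{(C\eps)^{d-1}}{(d-1)!}=O\Big(\frac{(C\eps)^{d-2}}{\eps\,(d-2)!}\Big).
\]
Recall that $\eps^3n\to\infty$. Summing over $d$, the branch nodes have expected total degree $O(\eps^3n)$, and the nodes of degree at least $4$ have expected total degree $O(\eps^4n)$. Let $\cD$ be the set of hyperedges that lie in $\cC$ or have two disjoint arms. By~\eqref{eq:twoarms} and the case $d=2$ above,
\begin{equation}\label{eq:D}
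\EE|\cD|\le(1+O(e^{-K})+o(1))M_0 .
\end{equation}

\emph{Lower bounds.} Fix a small $\delta>0$, and colour each hyperedge red independently with probability $\delta\eps$. Whp the uncoloured hyperedges form a component $U$ with $(2+o(1))(1-\delta)\eps n/m$ vertices. Given them, the number of red hyperedges with at least two vertices in $U$ is whp $(1+o(1))(1-\delta)^2\delta\eps M_0$, which tends to infinity.

Each of these red hyperedges lies on a cycle of $I$, and hence in $\cC$. Given $H$, the number of red hyperedges in $\cC$ is binomial with success probability $\delta\eps$. So whp $\cC$ contains at least $(1-\delta)^3M_0$ hyperedges. Each of them also raises the cycle rank of the component containing $U$. So whp $\sum_{z\in\cC}(\deg_\cC z-2)=\Omega(\eps^3n)$, and hence $N=\Omega(\eps^3n)$.

\emph{Conclusion.} Since $\delta$ is arbitrary, whp $\cC$ contains at least $(1-o(1))M_0$ hyperedges, all of them in $\cD$. Apply Markov's inequality and~\eqref{eq:D} to the excess of $|\cD|$ over this bound, and let $K\to\infty$ slowly. We find that whp both $\cD$ and $\cC$ contain $(1+o(1))M_0$ hyperedges. Our estimates for branch nodes now give admissibility and $S=(2+o(1))M_0$. Finally, all but $O(h)=o(S)$ hyperedges of a loose path have two disjoint arms along it, and only $o(S)$ members of $\cD$ lie outside $\cC$.
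\end{proof}

A \emph{random pairing} with given bipartite degrees is the multigraph obtained by matching the half-edges of the two sides uniformly at random. Call a branch node \emph{crowded} if it is within distance $2$ of another branch node. The next two sections prove the following statement, where
\[
\kappa:=\frac\gamma2=\frac38+\frac{\sqrt3\,\pi}{12}.
\]

\begin{proposition}\label{prop:pairing}
Let $\cC$ be a random pairing with admissible degrees. Then whp every path in $\cC$ has length at most $(\kappa+o(1))S$, and $\cC$ has a cycle of length at least $(\kappa-o(1))S$ with no crowded node.
\end{proposition}

\section{The loose case: heavy paths in the kernel}\label{sec:kernel}

Let $\cC$ be as in Proposition~\ref{prop:pairing}. Its \emph{kernel} $G$ is obtained by discarding the components that are cycles and suppressing the nodes of degree $2$. Give an edge $e$ of $G$ the weight $w_e$ equal to $3N/(2S)$ times the length of the corresponding path in $\cC$. The total weight is at most $3N/2$.

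\subsection{Local structure}
Let $\TT$ be the infinite $3$-regular tree with independent exponential weights $W_e$ of mean $1$. Call a vertex of $G$ \emph{$R$-regular} if its ball of radius $R$ is isomorphic, ignoring weights, to such a ball in $\TT$.

\begin{lemma}\label{lem:local}
Fix $R$ and $0<\eta<1/2$. Let $\varphi$ be a continuous symmetric function of the weights in a ball of radius $R$ in $\TT$, growing at most linearly in the three central weights and bounded in the others. Then whp:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item the vertices that are not $R$-regular have total degree $o(N)$, and the sum of $\varphi$ over the $R$-regular vertices is $(\EE\varphi+o(1))N$;
\item any $\eta N$ edges of $G$ have total weight $O(\eta\ln(1/\eta))N$;
\item the cycle components of $\cC$ have $o(S)$ edges, and there are $o(N)$ crowded nodes.
\end{enumerate}
\end{lemma}

\begin{proof}
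Start from a half-edge at a branch node, and reveal the pairing through nodes of degree $2$ until a branch node is reached. Suppose that $o(S)$ half-edges have been used so far, $O(1)$ of them at branch nodes. Two consecutive moves visit the two sides once each, so they hit a branch node with probability $(3+o(1))N/S$. Hence the weight of the kernel edge is asymptotically exponential with mean $1$. With probability $1-o(1)$ its other end is a new node of degree $3$.

Exploring from two random roots shows that their balls converge to independent balls of $\TT$. Chebyshev's inequality then gives (a) for bounded $\varphi$.

In particular $\sum_e\min\{w_e,T\}=(1-e^{-T}+o(1))\,3N/2$ for fixed $T$. Comparing with the bound $3N/2$ on the total weight gives
\[
\sum_e\max\{w_e-T,0\}\le(e^{-T}+o(1))\,3N/2.
\]
This proves (a) in general, and (b) follows by taking $T=\ln(1/\eta)$. It also shows that the total weight is $(1-o(1))3N/2$, which gives the first part of (c). The second part holds because a crowded node is incident with a kernel edge of weight $o(1)$.
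\end{proof}

\subsection{The problem on the infinite tree}
A union of cycles in a cubic graph is described at each vertex by a vector in
\[
\cE:=\{000,110,101,011\}.
\]
Suppose that two of the edges at a vertex offer rewards $y$ and $y'$. Using the third edge, rather than omitting it, changes the best total reward from these two edges by
\[
\Phi(y,y'):=\max\{y,y'\}-\max\{0,y+y'\}=-\operatorname{sgn}(yy')\min\{|y|,|y'|\}.
\]
The resulting distributional equation has an explicit solution.

\begin{lemma}\label{lem:rde}
Let $Y,Y'$ be independent with the distribution given, for $t\ge0$ and $u=e^{-t}$, by
\[
A(t):=\PP(Y>t)=\frac{3u}{3+u^2},\qquad B(t):=\PP(Y<-t)=\frac{u^2}{3+u^2}.
\]
Let $X:=\Phi(Y,Y')$, and let $W$ be an independent exponential variable of mean $1$. Then $W+X$ has the same distribution as $Y$, and $\PP(Y+Y'>0)=\kappa$.
\end{lemma}

\begin{proof}
The functions $A$ and $B$ decrease to $0$ and $A(0)+B(0)=1$, so they define a continuous distribution. We have $\PP(X>t)=2AB$ and $\PP(X<-t)=A^2+B^2$. The distribution function of $W+X$ is the unique bounded solution $F$ of $F(s)+F'(s)=\PP(X\le s)$ on $\mathbb R$. The distribution function of $Y$ solves this equation, because
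\[
-A'=\frac{3u(3-u^2)}{(3+u^2)^2}=A-2AB,\qquad -B'=\frac{6u^2}{(3+u^2)^2}=A^2+B^2-B.
\]
Next, $Y+Y'<0$ exactly when the variable of larger absolute value is negative. Substitute $u=\sqrt3\tan(\phi/2)$, so that $A=\frac{\sqrt3}2\sin\phi$ and $B=\frac12(1-\cos\phi)$ with $0\le\phi\le\pi/3$. Then
\[
\PP(Y+Y'<0)=2\int_0^{1/4}(1-A-B)\,dB=\frac7{16}-\frac{\sqrt3}2\int_0^{\pi/3}\sin^2\phi\,d\phi=\frac58-\frac{\sqrt3\,\pi}{12}.\qedhere
\]
\end{proof}

We now construct variables $X_{v,e}$ and $Y_{v,e}$, for each vertex $v$ of $\TT$ and each edge $e$ at $v$, such that
\begin{equation}\label{eq:bp}
Y_{v,e}=W_e+X_{u,e},\qquad X_{v,e}=\Phi(Y_{v,e'},Y_{v,e''}).
\end{equation}
Here $e=uv$, and $e',e''$ are the other edges at $v$. On a finite subtree with all degrees $1$ or $3$, let the variables $X_{v,e}$ at the leaves be copies of $X$, independent of each other and of the weights. Define the other variables by~\eqref{eq:bp}. By Lemma~\ref{lem:rde} these distributions are consistent. So they extend to a process on $\TT$ that is invariant under automorphisms.

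For $e=uv$, the variables $W_e,X_{u,e},X_{v,e}$ are independent. Put
\[
\beta_e:=W_e+X_{u,e}+X_{v,e},\qquad x^*_e:=\one_{\beta_e>0},\qquad \Delta_{v,e}:=\tfrac12(X_{u,e}-X_{v,e}).
\]
Note that $\Delta_{u,e}=-\Delta_{v,e}$. The next lemma says that $x^*$ is feasible, and that splitting each weight between its ends as $W_e/2\pm\Delta_{v,e}$ certifies its optimality.

\begin{lemma}\label{lem:dual}
Almost surely $(x^*_e)_{e\ni v}\in\cE$ for every $v$. Moreover,
\[
\EE[W_ex^*_e]=\kappa,\qquad \EE\max_{x\in\cE}\sum_{e\ni v}\big(\tfrac12W_e+\Delta_{v,e}\big)x_e=\frac{3\kappa}2.
\]
\end{lemma}

\begin{proof}
Fix $v$, and let $\Psi(x):=\sum_{e\ni v}Y_{v,e}x_e$ for $x\in\cE$. By~\eqref{eq:bp},
\[
\beta_e=Y_{v,e}+X_{v,e}=\max_{x_e=1}\Psi(x)-\max_{x_e=0}\Psi(x),
\]
and this is almost surely non-zero. Hence $(x^*_e)_{e\ni v}$ is the unique maximiser of $\Psi$ on $\cE$.

Any other $x\in\cE$ differs from it in exactly two coordinates $e,e'$, and
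\[
\Psi(x^*)-\Psi(x)\ge\max\{|\beta_e|,|\beta_{e'}|\}\ge\tfrac12(|\beta_e|+|\beta_{e'}|)=\tfrac12\sum_{f\ni v}\beta_f(x^*_f-x_f).
\]
Since $\frac12W_e+\Delta_{v,e}=Y_{v,e}-\frac12\beta_e$, the maximum in the statement is also attained at $x^*$. By symmetry $\EE[\Delta_{v,e}x^*_e]=0$, so its expectation is $\frac32\EE[W_ex_e^*]$.

Finally, $we^{-w}$ is the density of a sum $W+W'$ of two independent exponential variables. So Lemma~\ref{lem:rde} gives
\[
\EE[W_ex^*_e]=\PP(W+W'+X_{u,e}+X_{v,e}>0)=\PP(Y+Y'>0)=\kappa.\qedhere
\]
\end{proof}

\subsection{Rounding}
We do not need to know whether $x^*$ is determined by the weights. Instead we take its conditional expectation and round the resulting fractional solution.

We use the following theorem of Edmonds and Johnson~\cite{EJ}; see also~\cite[Chapter~29]{Sch}. In a finite multigraph with edge set $E$, a vector $x\in[0,1]^E$ is a convex combination of indicator vectors of subgraphs with all degrees even if and only if
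\begin{equation}\label{eq:EJ}
\sum_{e\in\partial U}|x_e-\one_{e\in F}|\ge1
\end{equation}
for every vertex set $U$ and every subset $F$ of odd size of its edge boundary $\partial U$.

For a vertex $v$ of degree $3$, let $\dist_v(x)$ be the $\ell^1$-distance from $(x_e)_{e\ni v}$ to the convex hull of $\cE$.

\begin{lemma}\label{lem:round}
Let $G$ be a finite multigraph, let $x\in[0,1]^{E(G)}$ and let $\eta>0$. If $v$ has degree $3$ and lies on no cycle of length at most $1/\eta$, put $y_v:=\min\{\frac12,\eta+\dist_v(x)\}$. Otherwise put $y_v:=\frac12$. Then there is a random set $J\subseteq E(G)$ such that $\PP(e\in J)=x_e$ for all $e$, and each vertex $v$ has odd degree in $J$ with probability at most $2y_v$.
\end{lemma}

\begin{proof}
Add a new vertex, and join it to each $v$ by two edges of value $y_v$. It suffices to verify~\eqref{eq:EJ} in this graph, since we may then take a random even subgraph with these marginals and delete the new edges.

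By complementing $U$ and passing to a component, we may assume that $U$ induces a connected subgraph of $G$. The two new edges at $v\in U$ contribute at least $2y_v$ to~\eqref{eq:EJ}, and at least $1$ if one of them is in $F$. So we may assume that $F\subseteq E(G)$ and $\sum_{v\in U}2y_v<1$. Then $y_v=\eta+\dist_v(x)$ for all $v\in U$, so $|U|<1/\eta$ and $U$ induces a tree.

For $v\in U$, let $z^v$ be a point of the convex hull of $\cE$ nearest to $(x_e)_{e\ni v}$. Take a random element of $\cE$ with mean $z^v$. As $U$ induces a tree, we can couple these elements so that they disagree on each inner edge $e=uv$ with probability $|z^u_e-z^v_e|$. Since $|F|$ is odd, there is always either a disagreement on an inner edge or a disagreement with $F$ on a boundary edge. Taking expectations and using the triangle inequality,
\[
1\le\sum_{v\in U}\dist_v(x)+\sum_{e\in\partial U\cap E(G)}|x_e-\one_{e\in F}|.
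\]
As $\dist_v(x)\le2y_v$, this proves~\eqref{eq:EJ}.
\end{proof}

\subsection{Back to the kernel}

\begin{lemma}\label{lem:system}
Whp every path in $\cC$ has length at most $(\kappa+o(1))S$, and $\cC$ contains $o(N)$ vertex-disjoint paths of total length at least $(\kappa-o(1))S$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. Consider the conditional expectations of $x^*_e$ and $\Delta_{v,e}$ given all the weights of $\TT$. By martingale convergence and the density of continuous functions in $L^1$, we can approximate them by bounded continuous functions $\tilde x_e\in[0,1]$ and $\tilde\Delta_{v,e}$ of the weights within some distance $R$ of $e$. By averaging, we may take these functions to commute with automorphisms and to satisfy $\tilde\Delta_{u,e}=-\tilde\Delta_{v,e}$ for $e=uv$. If the approximation is good enough, Lemma~\ref{lem:dual} and Jensen's inequality give
\begin{gather}
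\EE[W_e\tilde x_e]\ge\kappa-\eta,\qquad \EE\dist_v(\tilde x)\le\eta,\label{eq:primal}\\
\EE\max_{x\in\cE}\sum_{e\ni v}\big(\tfrac12W_e+\tilde\Delta_{v,e}\big)x_e\le\frac{3\kappa}2+\eta.\label{eq:dualapprox}
\end{gather}
Evaluate these functions on each edge of $G$ whose ends are $(R+1)$-regular, and set them to $0$ on the other edges.

\emph{Upper bound.} The weight of a path $Q$ in $G$ equals
\[
\sum_v\ \sum_{e\in Q,\,e\ni v}\big(\tfrac12w_e+\tilde\Delta_{v,e}\big).
\]
At an $(R+2)$-regular vertex other than an end of $Q$, the inner sum is at most the maximum in~\eqref{eq:dualapprox}. By Lemma~\ref{lem:local}, the other vertices contribute $o(N)$, and whp every $Q$ has weight at most $(3\kappa/2+\eta+o(1))N$.

A path in $\cC$ lies in a cycle component, or consists of a path of $G$ and parts of at most two more kernel edges. By Lemma~\ref{lem:local}(b) and (c), its length is at most $(\kappa+\eta+o(1))S$.

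\emph{Lower bound.} Apply Lemma~\ref{lem:round} to $\tilde x$, and let $\odd(J)$ be the number of vertices of odd degree in $J$. By~\eqref{eq:primal} and Lemma~\ref{lem:local}, whp $G$ is such that, averaging over $J$,
\[
\EE\big[w(J)-\eta^{-1/2}\odd(J)\big]\ge\big(3\kappa/2-O(\sqrt\eta)\big)N.
\]
Since $w(J)\le3N/2$, some $J$ has $w(J)\ge(3\kappa/2-O(\sqrt\eta))N$ and $\odd(J)=O(\sqrt\eta N)$.

Delete from $J$ all edges at vertices that have odd degree in $J$ or degree at least $4$ in $G$. What remains is a disjoint union of paths and cycles. Only $o(N)$ vertices lie on cycles of length at most $1/\eta$, so there are $O(\eta N)$ cycles, and we delete one edge from each. In all we have deleted $O(\sqrt\eta N)$ edges. So we are left with $O(\sqrt\eta N)$ disjoint paths, and by Lemma~\ref{lem:local}(b) we have lost weight $O(\sqrt\eta\ln(1/\eta))N$. Letting $\eta\to0$ slowly completes the proof.
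\end{proof}

\section{The loose case: joining the paths}\label{sec:join}

\begin{proof}[Proof of Proposition~\ref{prop:pairing}]
The upper bound is part of Lemma~\ref{lem:system}. For the lower bound, fix a small $\delta>0$. It suffices to find a suitable cycle of length $(\kappa-O(\sqrt\delta))S$ with probability $1-O(\sqrt\delta)$.

\emph{Setting links aside.} Repeat the following step $\delta N$ times. Choose a uniformly random half-edge at a node whose current degree is $3$, and delete its edge. Then repeatedly delete edges at nodes of degree $1$, and discard isolated nodes. This reveals only the deleted edges. So given these, the current graph is always a random pairing on the remaining half-edges. Let $\cC'$ be the final graph, with $S'$ edges.

A step deletes one edge of the current kernel. If that edge is a loop, the step also deletes the other kernel edge at its node. So there are always at least $(1-2\delta)N$ nodes of degree $3$, and the degrees remain admissible while at least $S/2$ edges remain.

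A given node of degree $2$ is deleted by at most six choices of the half-edge: those on its kernel edge, and those on loops at the ends of that edge. It is therefore deleted with probability at most $3/N$ in any one step, and at most $3\delta$ overall. In particular $\EE(S-S')=O(\delta S)$.

Call the path deleted in a step a \emph{link} if it joined two distinct nodes of degree $3$, and both of these survive in $\cC'$. These two nodes are its \emph{ports}. By Lemma~\ref{lem:local}(a) and the previous paragraph, a step taken while at least $S/2$ edges remain fails to give a link with probability at most $6\delta+o(1)$. By Markov's inequality, with probability $1-O(\sqrt\delta)$ we have $S'\ge(1-\sqrt\delta)S$ and there are at least $\delta N/2$ links.

Condition on a history of deletions with these properties. The links are pairwise disjoint, and they meet $\cC'$ only in their ports, which have degree $2$ in $\cC'$. The distribution of $\cC'$ is invariant under permuting the nodes of degree $2$ on each side. So we may first generate $\cC'$ without the labels of these nodes and choose in it paths as in Lemma~\ref{lem:system}. We then place the ports at uniformly random distinct nodes of degree $2$ on the correct sides.

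\emph{Using the links.} Let $K$ be a large constant depending on $\delta$. Before placing the ports, cut the paths into $s$ oriented \emph{segments} of $t:=KS/N$ nodes each. The leftovers contain $o(N)\,t=o(S)$ nodes. Hence $st\ge(\kappa-o(1))S'$ and $s=\Theta(N/K)$. Call the first $\delta t$ nodes of a segment its \emph{head} and the last $\delta t$ its \emph{tail}.

Order the two ports of each link in advance. Form a digraph on the segments, with an arc from $Q$ to $Q'$ for each link whose first port is in the tail of $Q$ and whose second port is in the head of $Q'$.

Let $\mathcal A$ and $\mathcal B$ be disjoint sets of $\delta s$ segments. The tails of $\mathcal A$ contain at least $c\delta^2S$ nodes of degree $2$ on each side, and so do the heads of $\mathcal B$. There are only $o(S)$ ports. So each link, given the positions of the earlier ones, yields an arc from $\mathcal A$ to $\mathcal B$ with probability at least $c\delta^4$. By Chernoff's bound there are at least $c\delta^5N$ such arcs, except with probability $e^{-c\delta^5N}$. Here $c$ does not depend on $K$. There are at most $4^s=e^{O(N/K)}$ pairs $(\mathcal A,\mathcal B)$, so for large $K$ whp this holds for all of them.

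Now discard the segments and links that contain a crowded node of $\cC$. By Lemma~\ref{lem:local}(c), whp there are $o(N)$ of these. Among the remaining $(1-o(1))s$ segments, there is still an arc from any set of $\delta s$ segments to any disjoint set of that size.

We finish with the depth-first search argument of~\cite{BKS}. Run the search on this digraph until the sets of finished and of unvisited segments have equal size. No arc leads from the first set to the second, so both have size less than $\delta s$. All other segments lie on the current directed path. An arc from one of its last $\delta s$ segments to one of its first $\delta s$ closes a directed cycle through at least $(1-5\delta)s$ segments.

Follow the links of this cycle, and cross each segment from the port in its head to the port in its tail. This gives a cycle in $\cC$ with no crowded node. Its length is at least $(1-O(\delta))st\ge(\kappa-O(\sqrt\delta))S$.
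\end{proof}

\section{Longest paths: proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~\ref{it:one} follows from Propositions~\ref{prop:lower} and~\ref{prop:upper}, since $\omega$ is arbitrary and $\lceil1/\theta\rceil=O(1/\theta)$.

For part~\ref{it:two}, we first show that Proposition~\ref{prop:pairing} applies to the core of $H$. Let $\hat H$ consist of independent uniform elements of $[n]^k$, whose number is Poisson with mean $\frac{n^k}{k!}\cdot\frac p{1-p}$. With probability $\exp(-O(n^{k-1}p+n^kp^2))=\Omega(1)$, no tuple repeats a vertex and no two tuples have the same underlying set. Conditioned on this event, $\hat H$ is distributed as $H$.

Given its degrees, the incidence multigraph of $\hat H$ is a random pairing. Its core is found by deleting edges at nodes of degree $1$, which reveals only those edges. So given the deleted edges, the core is a random pairing too. Hence the probability that the core has admissible degrees but violates Proposition~\ref{prop:pairing} is $o(1)$ for $\hat H$, and therefore also for $H$. By Lemma~\ref{lem:core}, whp the core $\cC$ of $H$ satisfies Proposition~\ref{prop:pairing} with $S=(4+o(1))\eps^2n/m^2$. Note that $\kappa S/2=(\gamma+o(1))\eps^2n/m^2$.

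A loose path in $H$ gives a path in $I$ through all its hyperedges. The part between its first and last node in $\cC$ lies in $\cC$, so it contains at most $(\kappa/2+o(1))S$ hyperedges. By Lemma~\ref{lem:core}, only $o(S)$ hyperedges lie outside this part. Thus $L\le(\kappa/2+o(1))S$.

Conversely, let $Q$ be the cycle from Proposition~\ref{prop:pairing}. Suppose that two hyperedges $e,e'$ on $Q$ share a vertex $x$ that does not join them along $Q$. If $x\notin Q$, then $e$ and $e'$ are branch nodes at distance $2$. If $x\in Q$, then $ex$ or $e'x$ is a chord of $Q$, and its ends are adjacent branch nodes. In both cases $Q$ has a crowded node, a contradiction. So the hyperedges on $Q$ form a loose cycle of length at least $(\kappa/2-o(1))S$. Deleting one hyperedge from a long loose cycle leaves a loose path, so both bounds hold for paths and for cycles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
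By Lemma~\ref{lem:profile}, $\theta\ell^*\to\infty$, so $L=(1+o(1))\ell^*$ whp. For $t=o(n)$, summing the $d_i$ gives
\[
f(t)=f(0)+t\ln(1+\eps)-(1+o(1))\frac{m^2t(t-1)}{2n}.
\]
We solve $f(\ell^*)=-3\ln\theta+O(1)$. In (a) we have $\theta\sim|\eps|$ and $\ell^*=O(|\eps|^{-1}\ln n)=o(\sqrt n)$. So the quadratic term is $o(1)$, and the claim follows from Theorem~\ref{thm:main}\ref{it:one}. In (b) we have $\ell^*=o(n)$, and we take the positive root of the quadratic. Part (c) follows from~\eqref{eq:stirling}, since $1+(1-x)\ln(1-x)/x=\sum_{i\ge1}x^i/(i(i+1))$ increases from $0$ to $1$ on $(0,1)$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\subsection{The case $j\ge2$}
Theorem~\ref{thm:main}\ref{it:one} gives the order of the fluctuations of $L$, but not their distribution. We expect a Gumbel limit on the scale $1/\theta$ when $\theta\to0$. Our lower bound is not constructive. It would be interesting to know whether an efficient algorithm can find paths asymptotically longer than those of length $\eps n/m^2$ found in~\cite{CGHKSZ}.

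\subsection{Loose paths far from the threshold}
For $j=1$ and constant $\eps>0$, we do not determine $L$. For graphs, the longest cycle in $G(n,c/n)$, divided by $n$, is known to converge when $c\ge20$~\cite{AF,A23}. For constant $c>1$ the kernel has a positive proportion of vertices of degree at least $4$. At such vertices a union of cycles is no longer described by parity alone, so Lemmas~\ref{lem:dual} and~\ref{lem:round} would need replacements.

\subsection{Critical window}
For $j\ge2$, Corollary~\ref{cor:main}(b) shows that the transition takes place at $|\eps|=\Theta(\sqrt{\ln n/n})$, well inside the range left open in~\cite{CGHKSZ}. For $j=1$ and $\eps=O(n^{-1/3})$, Theorem~\ref{thm:main} and monotonicity give $n^{1/3}/\omega\le L\le\omega n^{1/3}$ whp for every $\omega\to\infty$. We have not studied the limiting distribution of $L/n^{1/3}$.

\end{document}
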